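\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\tens}{\otimes}
\newcommand{\G}{\Gamma}
\newcommand{\K}{\mathcal{K}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\Ll}{\mathcal{L}}
\newcommand{\Dd}{\mathcal{D}}
\newcommand{\br}{\langle}
\newcommand{\ke}{\rangle}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\definitie}{\medskip\noindent\textbf{Definition.} }
\newcommand{\remark}{\medskip\noindent\textbf{Remark.} }
\newcommand{\proof}{\noindent\textit{Proof.} }
\newcommand{\qed}{\hfill$\square$\medskip}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]

\begin{document}
\title{Rigidity of the factors\\ arising from Yang--Baxter Brownian motions}
\author{Claude}
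\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
A finite dimensional solution $T$ of the Yang--Baxter equation which is
self-adjoint, cyclic and of norm less than one determines a symmetrization
of the full Fock space, a generalised Brownian motion, and a
$\mathrm{II}_1$ factor $\G_T$. We prove that the factor determines the
Brownian motion whenever $T$ satisfies a nondegeneracy condition and is not
a direct sum. This covers all invertible solutions. Every isomorphism of
$\G_T$ onto the factor of an arbitrary second solution is then, up to an
inner automorphism, the second quantization of an orthogonal map which
intertwines the two commutation relations. For all solutions, degenerate or
not, we show that the norms $\|T_1T_2\cdots T_r\|$ are monotone under
embeddings of the factors.
\end{abstract}

\section{Introduction}

A rule for symmetrizing the states of many particles produces creation and
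annihilation operators, and their sums generate a von Neumann algebra.
Bo\.zejko and Speicher \cite{BS96} called the resulting processes generalised
Brownian motions. Gu\c t\u a and Maassen built them from species of
structures \cite{GM1} and studied their von Neumann algebras in \cite{GM2}.
Do different symmetrizations lead to different algebras?

\noindent
A large supply of symmetrizations comes from the Yang--Baxter equation
\cite{BS94}. A particle carries an internal label from a finite dimensional
space $V$, and the exchange of two particles is governed by a matrix $T$ on
$V\tens V$. For $\dim V=1$ this matrix is a number $q$. One obtains the
$q$-Gaussian algebras \cite{BKS}, whose commutation relations are realized
in \cite{GM1} by the species of simple directed graphs.

\noindent
For finitely many fields and a small deformation the algebra forgets the
symmetrization, since it is a free group factor. This is due to Guionnet and
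Shlyakhtenko \cite{GS}; see \cite{Ya} for Yang--Baxter deformations. A
Brownian motion has infinitely many fields. In that case Caspers \cite{Ca},
building on \cite{BCKW}, separated $q\neq0$ from $q=0$, and Ding and Yang
\cite{DY} recently proved that the algebra determines the number $q$. Their
theorem is the closest predecessor of ours. It concerns $\dim V=1$ and does
not describe the isomorphisms.

\noindent
In this paper we recover the whole matrix, together with the fields. For a
class of solutions which contains all invertible ones, every isomorphism is
linear in the fields after conjugation by one unitary
(Theorem~\ref{th.main}). No hypothesis is placed on the second solution.

\noindent
The matrix case has a difficulty of its own. The strength of a crossing
depends on the labels. A bundle of strongly crossing particles can therefore
cross all other particles exactly as a single weakly crossing one does, and
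crossing strengths alone do not single out the one particle space. We
proceed in two steps. Among bundles of $r$ particles we first take one which
is crossed most strongly. A sharp estimate shows that an isomorphism can
modify it only at its two ends, and as $r\to\infty$ the ends converge to a
unitary. We then work downwards in strength, and tell the elementary
particles from the bundles by a closability property of multiplication.

\noindent
Several of our tools are known in the scalar case. The crossing operators
are matrix versions of the weak limits used in \cite{BKS,GM2}, whose averages
are central in \cite{BCKW,Ca,DY}. Lemma~\ref{le.tight} is an instance of
Popa's spectral gap argument \cite{Po}. It uses the rotation deformation and
the nearly coarse behaviour of its high order bimodules, an idea of Avsec
\cite{Av} developed in \cite{DP,DY,Is}.

\noindent
Section 2 contains the definitions, the examples and the statements. Section 3
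treats the bimodules of composite particles, and Section 4 locates the image
of the fields in these bimodules. The two steps above are carried out in
Sections 5 and 6.

\section{Yang--Baxter Brownian Motions}

A real Hilbert space and its complexification are denoted by the same
letter, and a subspace is \textit{real} if it is closed under conjugation.
Inner products are linear in the second variable. We write $T_i$ for $T$
acting on the tensor factors $i$ and $i+1$.

\definitie
Let $V$ be a real Hilbert space with orthonormal basis $e_1,\dots,e_d$. A
\textit{twist} is a self-adjoint operator $T$ on $V\tens V$ such that
$\|T\|<1$, $T_1T_2T_1=T_2T_1T_2$, and the numbers
$t_{abcd}=\br e_b\tens e_a,T(e_c\tens e_d)\ke$ satisfy $t_{abcd}=t_{bcda}$.

\medskip\noindent
Let $\K$ be a real Hilbert space of \textit{colours}. On $(V\tens\K)^{\tens2}$
let $T_\K$ act as $T$ on the labels and as the flip on the colours. A vector
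$e\tens f$ is a \textit{letter}, and a tensor product of $n$ letters is a
\textit{word} of degree $n$. We use the following standard facts.

\begin{itemize}
\item[(F1)] \cite{BS94} If $S$ is a self-adjoint solution of the braid
relation on $H\tens H$ with $\|S\|\le1$, then
$P_n=\sum_{\pi\in\mathrm S(n)}S_\pi\ge0$, where $S_\pi$ is the product along
a reduced expression of $\pi$. Positivity is strict if $\|S\|<1$. For the
inner products $\br\cdot,P_n\cdot\ke$, the adjoint of $a^*(h)=h\tens\cdot$ is
\[
a(h)=(\br h|\tens1)(1+S_1+S_1S_2+\dots+S_1\cdots S_{n-1}).
\]
The mirror formula holds on the right. For $S=T_\K$ we obtain the Fock space
$\F(\K)=\bigoplus_n\F_n(\K)$ with vacuum $\Omega$. The norm of $\F_n(\K)$ is
equivalent to the tensor norm.
\item[(F2)] \cite{BS94} The fields $s(h)=a^*(h)+a(\bar h)$ generate a von
Neumann algebra $\G_T(\K)$ on which the vacuum state $\tau$ is a faithful
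trace. Thus $\F(\K)=L^2(\G_T(\K))$. The adjoint reverses and conjugates words.
Right multiplication by $s(h)$ is right creation plus right annihilation.
\item[(F3)] \cite{Bo,Nou} We have $P_{m+n}=(P_m\tens P_n)R_{m,n}^*$, where
$R_{m,n}$ is the sum over the shuffles, and $P_{m+n}\le C_T\,P_m\tens P_n$.
Hence concatenation $\F_m\tens\F_n\to\F_{m+n}$ and its adjoint $R^*_{m,n}$
have norm at most $C_T^{1/2}$.
\item[(F4)] \cite{Kr,Nou} A finite combination $z$ of words of degree $n$
acts by left multiplication as $\sum_{k=0}^nU_k(R^*_{n-k,k}z)$, where
\[
U_k(h_1\tens\dots\tens h_n)=a^*(h_1)\cdots a^*(h_{n-k})\,
a(\bar h_{n-k+1})\cdots a(\bar h_n).
\]
Moreover $\|z\|\le C'_T(n+1)\|z\|_2$.
\end{itemize}

\noindent
Finite combinations of words are called \textit{polynomials}. A real
contraction $A$ of colour spaces acts letter by letter and gives a trace
preserving unital completely positive map $\G(A)$. Indeed isometries give
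embeddings, projections give conditional expectations, and $A$ is a
composition of the two. The expectation onto $\G_T(\K)$ is denoted by $E_\K$.

\noindent
Suppose that the colour space is a finite orthogonal sum. Then $\F_n$ is the
topological direct sum of the subspaces in which a summand is prescribed for
each position. So it makes sense to say that a vector \textit{contains only}
words with certain arrangements of these summands. Annihilation deletes a
letter and keeps the order of the remaining colours.

\subsection{Crossing Operators}

\definitie
The \textit{crossing operators} $\Psi_{ab}$ are given on $V^{\tens n}$ by
\[
T_1\cdots T_n(w\tens e_b)=\sum_a e_a\tens\Psi_{ab}w .
\]
On $\F(\K)$ they act on the labels only. For an invariant subspace $X$ we
write $\nu(X)$ for the norm of the matrix $\Psi=(\Psi_{ab})$ on $X^d$, and we
put $\nu_n=\nu_n(T)=\|T_1\cdots T_n\|$.

\medskip\noindent
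Let $g_k,g_k'$ be weakly null sequences of real colours with
$\br g_k,g'_k\ke\to c$. By (F1), for polynomials $z$ and hence for all
$z\in\F(\K)$,
\begin{equation}\label{eq.limit}
s(e_a\tens g_k)\,z\,s(e_b\tens g_k')\longrightarrow c\,\Psi_{ab}z
\quad\text{weakly.}
\end{equation}
In particular every $\Psi_{ab}$ is self-adjoint. In the same way
$E_\K(s(e_a\tens g)\,z\,s(e_b\tens g'))=\br g,g'\ke\Psi_{ab}z$ for $g,g'\perp\K$.
By the braid relation $T_1\cdots T_n$ intertwines $P_n\tens1$ with
$1\tens P_n$. Therefore
\[
\nu(\F_n)=\nu_n,\qquad \nu_{n+1}\le\|T\|\,\nu_n .
\]
From the definition and from cyclicity,
\begin{equation}\label{eq.coproduct}
\Psi_{ab}(w\tens w')=\sum_c\Psi_{ac}w\tens\Psi_{cb}w',\qquad
\br e_c,\Psi_{ab}e_d\ke=t_{cadb}=\br e_a,\Psi_{dc}e_b\ke .
\end{equation}
Hence, if $W\subset V$ is real and invariant, $\Psi$ is block diagonal with
respect to $W\oplus W^\perp$. The $n$-th power of the self-adjoint matrix
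$\Psi_{ab}|_V$ is a compression of $T_1\cdots T_n$, so $\nu_n>0$ for all $n$
when $T\ne0$.

\noindent
Let $V_+$ be the orthogonal complement in $V$ of the common kernel of the
$\Psi_{ab}$. By cyclicity and $\bar t_{abcd}=t_{dcba}$, the space $V_+$ is
real and $T$ is supported on $V_+\tens V_+$.

\medskip\noindent
Let $\G_T=\G_T(\ell^2)$. A central element $z$ of $\G_T$ satisfies
$z=\Psi_{11}z$ by (\ref{eq.limit}), so it is scalar. Thus $\G_T$ is a
$\mathrm{II}_1$ factor, as is known \cite{Kr}.

\begin{lemma}\label{le.scalar}
Let $y\in\F(\K\oplus L)$ have finite degree. If $E_\K(yy^*)$ is scalar, then
$a(h)y=0$ for all $h\in V\tens\K$.
\end{lemma}
\proof
Let $m$ be maximal such that $a(h_1)\cdots a(h_m)y\neq0$ for some
$h_i\in V\tens\K$, and suppose that $m\ge1$. For a homogeneous polynomial $z$
of degree $2m$ with colours in $\K$ we have $\br y,zy\ke=\tau(zyy^*)=0$. In
(F4) only the term $k=m$ contributes to this inner product. Since
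$R^*_{m,m}$ is invertible, we can choose $z$ so that this term equals
$\|a(h_1)\cdots a(h_m)y\|^2$. This is a contradiction.
\qed

\subsection{The Rigidity Theorem}

\definitie
A twist is \textit{connected} if $T\ne0$ and $T$ is not a direct sum. The
latter means that there is no real subspace $0\neq W\ne V$ such that the form
$t$ vanishes whenever one argument is in $W$ and another in $W^\perp$.

\definitie
A twist is \textit{nondegenerate} if there is an orthogonal decomposition
$V=\bigoplus_iV_i$ into real invariant subspaces, the \textit{blocks}, with the
following property. For each $j$ let $S_j$ be the sum of the blocks $V_i$
with $T(V_i\tens V_j)\neq0$. Then the operators $\Psi_{ab}$ have no common
kernel on $S_j^{\tens3}$.

\medskip\noindent
By (\ref{eq.coproduct}) we then have $T(V_i\tens V_j)\subset V_j\tens V_i$,
and there is no common kernel on $S_j^{\tens2}$ either.

\medskip\noindent\textbf{Examples.}

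\noindent\textbf{1) Invertible twists.}
These are connected, and nondegenerate with the single block $V$.

\noindent\textbf{2) Graphs of invertible twists.}
Suppose that each $T:V_i\tens V_j\to V_j\tens V_i$ is zero or invertible, and
join $i$ to $j$ in the second case, allowing loops. Then $T_1T_2T_3$ is
injective on $S_j^{\tens3}\tens V_j$, so $T$ is nondegenerate. If the graph is
connected and has an edge, $T$ is connected. Indeed, in a direct sum no edge
could join a block on which $W$ has a nonzero projection to one on which
$W^\perp$ has. One dimensional blocks give Speicher's relations
$T(e_i\tens e_j)=q_{ij}\,e_j\tens e_i$ \cite{Sp}.

\noindent\textbf{3) Two kinds of particles.}
Let $V=V_1\oplus V_2$ and $R=\sum_kA_k\tens B_k$, with $A_k,B_k$ arbitrary real
symmetric matrices on $V_1,V_2$. Assume that $R$ is invertible and $\|R\|<1$.
Let $T$ be $\mathrm{flip}\circ R$ on $V_1\tens V_2$, the adjoint of this map on
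$V_2\tens V_1$, and zero on $V_i\tens V_i$. Both sides of the braid relation
vanish, and $T$ is a twist as in 2).

\begin{theorem}\label{th.norms}
Let $T,T'$ be arbitrary twists. If $\G_T$ embeds in a corner of $\G_{T'}$,
then $\nu_r(T)\le\nu_r(T')$ for all $r\geq1$.
\end{theorem}

\begin{theorem}\label{th.main}
Let $T$ be a connected nondegenerate twist on $V$, let $T'$ be any twist on
$V'$, and let $\K=\ell^2$. For every isomorphism $\theta:\G_T\to\G_{T'}$ there
are a unitary $u\in\G_{T'}$ and a real orthogonal map $U$ of $V\tens\K$ onto
$V'\tens\K$ such that
\[
(U\tens U)T_\K=T'_\K(U\tens U),\qquad \theta(s(h))=u^*s(Uh)u
\quad(h\in V\tens\K).
\]
The group $\mathrm{Out}(\G_T)$ is isomorphic to the group of orthogonal $U$
for which $U\tens U$ commutes with $T_\K$. The fundamental group of $\G_T$ is
trivial.
\end{theorem}

\noindent
Conversely, any such $U$ induces an isomorphism, because $U^{\tens n}$
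intertwines the operators $P_n$. The proofs occupy the remaining sections.

\section{Bimodules of Composite Particles}

In this section the twist is arbitrary, and $N=\G_T(\K)$ acts on both sides
of $\F(\K\oplus L)$.

\definitie
A \textit{particle} over $\K$ is a closed subspace $X\subset\F_t(\K\oplus L)$,
$t\ge1$, which is invariant under the crossing operators and is killed by all
left and right annihilation operators with colours in $\K$. We write $\Hh_X$
for the closed span of the vectors $\alpha\tens x\tens\beta$, where $x\in X$
and $\alpha,\beta$ are words with colours in $\K$.

\medskip\noindent
The largest particle $X_t$ of degree $t$ is the orthogonal complement of the
words that begin or end with a colour in $\K$. We have $X_1=V\tens L$ and
$\nu(X_t)\le\nu_t$. The \textit{width} of a word is the number of its letters
from the first to the last one with colour in $L$, both included.

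\noindent
We can treat a particle as a single new letter. On the tensor square of
$(V\tens\K)\oplus X$ define a self-adjoint operator $\tilde T$ which is $T_\K$
on two ordinary letters, zero on $X\tens X$, and
\[
\tilde T\big(x\tens(e_b\tens f)\big)=\sum_a(e_a\tens f)\tens\Psi_{ab}x .
\]
The last map has norm $\nu(X)$. It and its adjoint are restrictions of the
block transpositions $T_1\cdots T_t$ and $T_t\cdots T_1$. So the braid relation
holds on triples with at most one $X$. On the other triples both sides vanish.

\begin{lemma}\label{le.decomp}
The space $\Hh_X$ is an $N$-bimodule. Concatenation identifies it with the part
of the Fock space of $\tilde T$ with exactly one letter from $X$. Moreover
\[
\F(\K\oplus L)=\F(\K)\oplus\bigoplus_{t\ge1}\Hh_{X_t},
\]
and $\Hh_{X_t}$ contains only words of width at most $t$.
\end{lemma}
\proof
Apply (F1) to $a(h)(\alpha\tens x\tens\beta)$ with $h\in V\tens\K$. The terms
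which delete a letter of $x$ add up to zero, because $X$ is killed by
annihilators. The other terms are those given by $\tilde T$. Thus concatenation
intertwines the creation and annihilation operators with colours in $\K$, on
the left and likewise on the right. Taking adjoints reduces
$\br\alpha\tens x\tens\beta,\alpha'\tens x'\tens\beta'\ke$ to inner products
$\br x,\alpha''\tens x''\tens\beta''\ke$. In both spaces these vanish unless
$\alpha''$ and $\beta''$ are empty. This proves the identification, and also
the orthogonality of the spaces $\Hh_{X_t}$. They span by induction on the
degree, since $\F_t$ is spanned by $X_t$ and the words which begin or end in
$\K$. The statement about width is clear.
\qed

\begin{lemma}\label{le.coarse}
Let $\nu=\nu(X)\le\frac12$, and let $\sigma:\F(\K)\tens X\tens\F(\K)\to\Hh_X$
be concatenation. Then $\|\sigma^*\sigma-1\|\le6C_T^2\nu$. For small $\nu$ the
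map $\sigma$ is therefore invertible. It intertwines left and right
multiplication by a fixed polynomial up to an error of norm $O(\nu)$, uniformly
in $X$.
\end{lemma}
\proof
Compute $\sigma^*\sigma$ in the Fock space of $\tilde T$. Collect the
permutations which move $j$ letters from the left of $X$ to its right and $j'$
letters the other way. Each factors uniquely, with additive lengths, into
inverse shuffles which bring these letters next to $X$, permutations within
the four resulting groups of letters, the exchange of the two moving groups
across $X$, and shuffles on both sides. The exchange has norm at most
$\nu^{j+j'}$, also in the Fock norms, as it intertwines the operators $P_n$
of the groups. By (F3) the sum of these terms has norm at most
$C_T^2\nu^{j+j'}$. This bound holds on the whole tensor product, because the
bidegree is shifted by a fixed amount. The term $j=j'=0$ is the identity, and
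summation gives the estimate.

\noindent
The map $\sigma$ has dense range and satisfies $a^*(h)\sigma=\sigma a^*(h)$.
Hence $\sigma^{-1}a(h)\sigma=(\sigma^*\sigma)^{-1}a(h)\,\sigma^*\sigma$, and
the same holds on the right.
\qed

\noindent
The next estimate has no constant in front of $\nu(X)$. We will need this when
we consider cases of equality.

\begin{lemma}\label{le.angle}
Let $\K_0\subset\K$ be a closed real subspace. Take finitely many
$y_i,y_i'\in N$ in the kernel of $E_{\K_0}$. Let $\zeta_i,\zeta'_i$ be finite
combinations of vectors $\alpha\tens x\tens\beta\in\Hh_X$ in which $\alpha$ and
$\beta$ have colours in $\K_0$. Then $v=\sum y_i\zeta_i$ and
$v'=\sum\zeta_i'y_i'$ satisfy
\[
|\br v,v'\ke|\le\nu(X)\,\|v\|\,\|v'\| .
\]
\end{lemma}
\proof
Work in the Fock space of $\tilde T$, and call an ordinary letter \textit{new}
if its colour is orthogonal to $\K_0$. In $v$ all new letters stand to the left
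of $X$, since this property is preserved by the left action of $N$. In $v'$ they
stand to the right. Decompose $v=\sum v_n$ and $v'=\sum v'_n$ orthogonally
according to the number of new letters. By (F4), matrix coefficients of $N$
between vectors without new letters factor through $E_{\K_0}$. So $v_0=v_0'=0$.

\noindent
Now multiply the crossing between $X$ and new letters by $\lambda>0$, with
$\lambda\nu(X)\le1$. The result is again a self-adjoint contraction satisfying
the braid relation, so its Fock form is positive by (F1). The norms of $v_n$ and
$v_n'$ are unchanged, whereas $\br v_n,v_n'\ke$ is multiplied by $\lambda^n$.
The Cauchy--Schwarz inequality gives
$|\br v_n,v_n'\ke|\le\nu(X)^n\|v_n\|\|v'_n\|$. Sum over $n\ge1$.
\qed

\section{The Fields at Infinity}

From now on $\K=\ell^2$ with basis $(f_k)$, $M=\G_T$ and $N=\G_{T'}$. Fock spaces
refer to $T'$ unless marked otherwise, and $\nu_r'=\nu_r(T')$. Let $p\in N$ be a
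nonzero projection and $\theta:M\to pNp$ a normal unital embedding. We assume
that $V=V_+$. This is automatic for connected twists, and for
Theorem~\ref{th.norms} we may restrict $T$ to $V_+$. Put
\[
y_k(e)=\theta(s(e\tens f_k)),\qquad y_{a,k}=y_k(e_a).
\]
We call a sequence of vectors \textit{tight} if its components of degree
greater than $D$ tend to zero uniformly as $D\to\infty$.

\begin{lemma}\label{le.tight}
The sequence $(y_k(e))_k$ is tight for every $e\in V$.
\end{lemma}
\proof
Write $e=\sum_{a,b}\Psi_{ab}e^{ab}$ with $e^{ab}\in V$, and put
$A_{ab}z=\frac1n\sum_{l\le n}y_{a,l}\,z\,y_{b,l}$. For $k\neq l$ the product
$s(e_a\tens f_l)s(e^{ab}\tens f_k)s(e_b\tens f_l)$ is
$s(\Psi_{ab}e^{ab}\tens f_k)$ plus a word of degree three. These words are
orthogonal for different $l$. With $C$ independent of $n$ and $k>n$, we get
\begin{equation}\label{eq.average}
\Big\|y_k(e)-\sum_{a,b}A_{ab}\,y_k(e^{ab})\Big\|_2\le\frac C{\sqrt n},\qquad
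\Big\|\frac1n\sum_{l\le n}y_{a,l}\tens y_{b,l}^{\rm op}\Big\|_{\min}
\le\frac C{\sqrt n}.
\end{equation}
The second bound is computed in $M$. It follows from
$\sum_la^*(e_a\tens f_l)a(e_a\tens f_l)\le C_T$, which is a case of (F3).

\noindent
Given $\varepsilon>0$, fix $n$ with $n^{-1/2}\le\varepsilon$. For $l\le n$
approximate $y_{a,l}$ within $\varepsilon$ in $2$-norm by
$y^0_{a,l}=\G(cQ)y_{a,l}$, where $c<1$ and $Q$ is a finite rank projection. By
(F4) these elements are norm limits of polynomials. By complete positivity
they still satisfy the second bound in (\ref{eq.average}). Let $A^0_{ab}$ be
the operators formed with them.

\noindent
Take $L=\K$, and let $\rho$ be the automorphism of $\G_{T'}(\K\oplus L)$ induced
by a rotation through an angle $\varphi>0$. Choose $\varphi$ so small that
$\|\rho(y_{a,l})-y_{a,l}\|_2\le\varepsilon$ for $l\le n$. Then, uniformly in $k>n$,
\[
\Big\|\rho(y_k(e))-\sum_{a,b}A^0_{ab}\,\rho(y_k(e^{ab}))\Big\|_2=O(\varepsilon).
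\]
By Lemma~\ref{le.coarse} there is an $m$ such that the $A^0_{ab}$ have norm
$O(\varepsilon)$ on $\bigoplus_{t\ge m}\Hh_{X_t}$. So the component of
$\rho(y_k(e))$ in this subspace is $O(\varepsilon)$. The subspace contains all
words with at least $m$ colours in $L$, because these are orthogonal to the
other summands. For a unit vector $z\in\F_D(\K)$, the number of colours in $L$
has in the state $\rho(z)$ the binomial distribution with parameters $D$ and
$\sin^2\varphi$. For all $D$ beyond some $D_0$ it is at least $m$ with
probability at least $\frac12$. Hence the part of $y_k(e)$ of degree greater
than $D_0$ is $O(\varepsilon)$ for all $k>n$.
\qed

\begin{proposition}\label{pr.eta}
There are a real Hilbert space $L$ and a linear map
$\eta:V\to\F(\K\oplus L)\ominus\F(\K)$ such that $\eta_a=\eta(e_a)$ is
self-adjoint and
\begin{equation}\label{eq.eta}
E_\K(\eta_a\,\theta(m)\,\eta_b)=\theta(\Psi_{ab}m)\qquad(m\in M).
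\end{equation}
If all $y_k(e)$ have degree one, so has $\eta(e)$. Replacing $\theta$ by
$\Ad u\circ\theta$ replaces $\eta$ by $u\eta u^*$.
\end{proposition}
\proof
Fix a free ultrafilter $\omega$. On the ultrapower $(\K^{\tens n})^\omega$ let
$p_i$ be the supremum of the finite rank projections of $\K$ acting on the
$i$-th factor. These projections commute. Let $G_n$ be the range of
$\prod_i(1-p_i)$. Then
\[
(\K^{\tens n})^\omega=\bigoplus_{I\subset\{1,\dots,n\}}\K^{\tens I^c}\tens G_{|I|}.
\]
For $L$ of large enough dimension there are real isometries
$G_n\to L^{\tens n}$ which commute with $\mathrm S(n)$, because $L^{\tens n}$
contains as many copies of the regular representation as we wish. They give
isometries $(\K^{\tens n})^\omega\to(\K\oplus L)^{\tens n}$ which commute with
permutations, and with tensoring by or contracting against a vector of $\K$.

\noindent
The operators in (F1) are built from these operations and from operations on
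labels. We therefore obtain an isometry
$\iota:\bigoplus_n\F_n(\K)^\omega\to\F(\K\oplus L)$ which commutes with the
adjoint and with multiplication by polynomials. It is defined on tight
sequences. On tight sequences bounded in operator norm it is $N$-bimodular, by
Kaplansky's density theorem. Put $\eta(e)=\iota((y_k(e))_k)$. Its component in
$\F(\K)$ is the weak limit of $y_k(e)$, which is zero. Formula (\ref{eq.eta})
follows from (\ref{eq.limit}), and the last two assertions are clear.
\qed

\noindent
We multiply $L^2$-vectors as affiliated operators. For $L'\perp L''$,
$\zeta\in\F(\K\oplus L')$ and $\zeta'\in\F(\K\oplus L'')$, the relation
$E_{\K\oplus L'}E_{\K\oplus L''}=E_\K$ gives
\begin{equation}\label{eq.fusion}
\|\zeta\zeta'\|_2^2=\tau\big(E_\K(\zeta^*\zeta)\,E_\K(\zeta'\zeta'^*)\big).
\end{equation}
Let $L_1,L_2,\dots$ be orthogonal copies of $L$, carrying copies $\eta^{(j)}$ of
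$\eta$. We extend $\eta$ linearly to $V^{\tens r}$ by
\[
\eta(e_{a_1}\tens\dots\tens e_{a_r})=\eta_{a_1}^{(1)}\cdots\eta^{(r)}_{a_r}.
\]
By (\ref{eq.eta}) and (\ref{eq.fusion}) these are $L^2$-vectors, with
$p\,\eta(w)\,p=\eta(w)$ and
\begin{equation}\label{eq.inner}
E_\K(\eta(w)^*\eta(w'))=E_\K(\eta(w')\eta(w)^*)=\br w,w'\ke\,p .
\end{equation}
So multiplication by $\eta(w)$, on either side, is bounded on vectors that use
other copies of $L$. This lets us approximate the factors of a product by
polynomials, one after the other. In particular $\eta(w)$ contains only words
in which each of $L_1,\dots,L_r$ occurs, and in which $L_i$ precedes $L_j$ for
$i<j$. Put
\[
\Xi_r=(V'\tens L_1)\tens\dots\tens(V'\tens L_r).
\]
This is a particle with $\nu(\Xi_r)\le\nu'_r$, and $\eta(w)$ has width $r$ if
and only if it lies in $\Hh_{\Xi_r}$.

\begin{proposition}\label{pr.width}
Let $(w_a)\in(V^{\tens r})^d$ be an eigenvector of $\Psi^*\Psi$ with eigenvalue
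greater than $(\nu'_{m+1})^2$. Then the vectors $\eta(w_a)$ contain only words
of width at most $m$.
\end{proposition}
\proof
Iterating (\ref{eq.eta}) expresses $\br\eta(w),\theta(x)\eta(w')\theta(x')\ke$,
for $x,x'\in M$, through the crossing operators. Up to the factor $\tau(p)$, the
same expression holds for the vectors $w\tens(g_1\tens\dots\tens g_r)$ in the
Fock space of $T$ over $\K\oplus\R^r$, where $(g_j)$ is the basis of $\R^r$. The
two families thus generate isomorphic $M$-bimodules, and (\ref{eq.limit}) gives
\[
y_{a,k}\,\eta(w)\,y_{b,k}\longrightarrow\eta(\Psi_{ab}w)\quad\text{weakly.}
\]
Let $\Theta_{ab}$ be the weak limit along $\omega$ of the operators
$\zeta\mapsto y_{a,k}\zeta y_{b,k}$ on $\F(\K\oplus L_1\oplus\dots\oplus L_r)$.
These are self-adjoint and preserve each $\Hh_{X_t}$. We have just seen that
$\eta$ intertwines $\Psi^*\Psi$ with $\Theta^*\Theta$.

\noindent
It remains to show that $\|\Theta\|\le\nu_t'$ on $\Hh_{X_t}^d$. Take
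$\zeta_a,\zeta_b'$ as in Lemma~\ref{le.angle}, with $\K_0$ finite dimensional.
The bounded sequence $y_{a,k}$ is tight and weakly null, so
$E_{\K_0}(y_{a,k})\to0$ strongly. Lemma~\ref{le.angle} gives
\[
\Big|\sum_{a,b}\br\zeta_a,\Theta_{ab}\zeta_b'\ke\Big|\le\nu'_t\,\lim_\omega
\Big\|\sum_ay_{a,k}\zeta_a\Big\|\,\Big\|\sum_b\zeta_b'y_{b,k}\Big\|.
\]
Since $y_{a,k}y_{b,k}\to\delta_{ab}p$ weakly, the right hand side is at most
$\nu'_t\|\zeta\|\|\zeta'\|$.
\qed

\noindent\textit{Proof of Theorem \ref{th.norms}.}
Suppose that $\nu_r>\nu'_r$. An eigenvector for $\nu_r^2$ then gives a nonzero
$\eta(w)$ of width at most $r-1$. But each of its words has at least $r$ colours
outside $\K$.
\qed

\section{The Conjugating Unitary}

In this section $T$ is connected and nondegenerate, and $\nu_r=\nu'_r$ for all
$r$. The last condition holds if $T'=T$. By Theorem~\ref{th.norms} it also holds
if $M\cong N$.

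\begin{proposition}\label{pr.unitary}
We have $p=1$. There are a unitary $u\in N$ and a nonzero vector $e$ in one of
the blocks such that $u\eta(e)u^*\in V'\tens L$.
\end{proposition}

\noindent
The proof rests on three lemmas.

\begin{lemma}\label{le.pure}
There is a $j$ such that, for $S=S_j$, the spaces
$\Y_r=\{w\in S^{\tens r}:\eta(w)\in\Hh_{\Xi_r}\}$ have the following properties.
They satisfy $\Y_{r+s}\subset\Y_r\tens\Y_s$. Each $\Y_r$ contains a nonzero vector
from a tensor product of blocks. Moreover there is a $D$ such that $\eta(w)$ has
width at most $D$ for all $w$ in $S^{\tens2}$ or $S^{\tens3}$.
\end{lemma}
\proof
The operator $\Psi^*\Psi$ preserves each space
$V_{i_1}\tens\dots\tens V_{i_r}\tens V_j$. Take an eigenvector for $\nu_r^2>0$ in
one of them. Then all $V_{i_k}$ lie in $S_j$. Since
$\nu'_{r+1}\le\|T'\|\nu_r'<\nu_r$, Proposition~\ref{pr.width} puts its components
in $\Y_r$. Choose a $j$ which occurs for infinitely many $r$.

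\noindent
Let $w=\sum_cw_c\tens z_c\in\Y_{r+s}$ with $z_c$ orthonormal in $S^{\tens s}$. By
(\ref{eq.inner}), $\eta(w_c)$ is the image of $\eta(w)$ under the bounded map
$\zeta\mapsto E_{\K\oplus L_1\oplus\dots\oplus L_r}(\zeta\,\eta(z_c)^*)$, where
$\eta(z_c)$ uses the last $s$ copies of $L$. This map sends $\alpha\xi\xi'\beta$,
with $\xi\in\Xi_r$ and $\xi'\in\Xi_s$, to
$\alpha\xi\,E_\K(\xi'\beta\,\eta(z_c)^*)\in\Hh_{\Xi_r}$. So $w_c\in\Y_r$. With the
mirror argument we get the inclusion, and from it the second property for all $r$.

\noindent
By nondegeneracy, $S^{\tens2}$ and $S^{\tens3}$ are spanned by components of
eigenvectors of $\Psi^*\Psi$ with nonzero eigenvalue. Since $\nu'_m\to0$,
Proposition~\ref{pr.width} provides $D$.
\qed

\noindent
Put $\Dd_r=\F(\K)\tens\Xi_r$. For any further colour space $L'$ let $\sigma_r$ be
concatenation on $\Dd_r\tens\F(\K\oplus L')$. Since $\Xi_r$ is also a particle
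over $\K\oplus L'$, Lemma~\ref{le.coarse} applies. As $r\to\infty$, the map
$\sigma_r$ is asymptotically isometric and asymptotically intertwines right
multiplication by each polynomial.

\noindent
Let $\Dd=\prod_\omega\Dd_r$. For a Hilbert space $G$, the ultraproduct
$\prod_\omega(\Dd_r\tens G)$ contains $\Dd\tens G$. We call the orthogonal
complement the \textit{escaping part}, and write $v^{\rm e}$ for the component of
$v$ in it. An operator $1\tens A$, with $A:G\to G'$ bounded, respects this
decomposition, because it and its adjoint preserve the spaces $\Dd\tens G$,
$\Dd\tens G'$. If $A$ has finite rank, it kills the escaping part.

\begin{lemma}\label{le.end}
There is a bounded sequence $w_r\in\Y_r$ with $\lim_\omega\|w_r\|=1$ such that
\[
(\sigma_r^{-1}\eta(w_r))_r=\sum_i\kappa_i\tens b_i\in\Dd\tens\F(\K),
\]
where the $\kappa_i$ are orthonormal, $b_i\in N$ and $\sum_ib_i^*b_i=p$.
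\end{lemma}
\proof
Fix $s$ so large that Lemma~\ref{le.coarse} gives an invertible concatenation map
for $\Xi_s$. There is then a bounded idempotent $\Pi$ on $\Hh_{\Xi_s}$ which fixes
$\alpha\tens\xi\tens\beta$ if $\alpha$ is empty and kills it otherwise. Let $(z_c)$
be an orthonormal basis of $\Y_s$, and let $Z_c=\eta(z_c)$, placed in fixed
copies of $L$ different from $L_1,L_2,\dots$. Choose unit vectors
$\sum_cw_{r,c}\tens z_c\in\Y_{r+s}$ and put
\[
B_c=(\sigma_r^{-1}\eta(w_{r,c}))_r,\qquad\gamma_c=\lim_\omega\|w_{r,c}\|^2 .
\]
Then $\sum_c\gamma_c=1$. By (\ref{eq.inner}), for polynomials $m\in N$,
\begin{equation}\label{eq.B}
\|B_cm\|^2=\gamma_c\|pm\|_2^2 .
\end{equation}
We claim that $B_c^{\rm e}=0$. By (\ref{eq.B}) the map $m\mapsto B_c^{\rm e}m$
extends to a contraction $C_c$ on $L^2(N)$. It vanishes on $(1-p)L^2(N)$ and
intertwines right multiplication by polynomials. Hence $C_c^*C_{c'}$ is left
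multiplication by an element $g_{cc'}\in pNp$.

\noindent
Choose polynomials $Z_c^0\in\Hh_{\Xi_s}$ with
$\sum_c\|Z_c-Z_c^0\|_2\le\varepsilon$, and put $v=\sum_cB_cZ_c^0$. The vector
$\sum_c\eta(w_{r,c})Z_c$ lies in $\Hh_{\Xi_{r+s}}$, so its preimage under
$\sigma_r$ is fixed by $1\tens\Pi$. With (\ref{eq.fusion}) and (\ref{eq.inner})
this gives $\|v-(1\tens\Pi)v\|\le\|1-\Pi\|\,\varepsilon$.

\noindent
The operator $b\mapsto\Pi(bZ_c^0)$ on $\F(\K)$ has finite rank. Indeed, if the word
$b$ is longer than the degree of $Z_c^0$, or has a colour orthogonal to those of
$Z_c^0$, some letter of $b$ survives on the left in every term of the product. It
follows that $v^{\rm e}$ is the escaping part of $v-(1\tens\Pi)v$, and so
$\|v^{\rm e}\|\le\|1-\Pi\|\,\varepsilon$. On the other hand
\[
\|v^{\rm e}\|^2=\Big\|\sum_cB_c^{\rm e}Z_c^0\Big\|^2
=\sum_{c,c'}\tau\big(g_{cc'}\,E_\K(Z^0_{c'}Z_c^{0*})\big).
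\]
As $\varepsilon\to0$, $E_\K(Z^0_{c'}Z_c^{0*})$ tends to $\delta_{cc'}p$ in $L^1$.
The right hand side tends to $\sum_c\tau(g_{cc})=\sum_c\|B_c^{\rm e}\|^2$, which
proves the claim.

\noindent
Now take $c$ with $\gamma_c>0$ and $w_r=\gamma_c^{-1/2}w_{r,c}$. We obtain the
required expansion with $b_i\in L^2(N)$. By (\ref{eq.B}), $\sum_ib_i^*b_i=p$, so
the $b_i$ are bounded.
\qed

\begin{lemma}\label{le.strip}
Let $\zeta\in\F(\K\oplus L')$ and let $\Ll\subset\F(\K\oplus L')$ be a closed
subspace. If $\eta(w_r)\zeta\in\sigma_r(\Dd_r\tens\Ll)$ for all large $r$, then
$b_i\zeta\in\Ll$ for all $i$.
\end{lemma}
\proof
For a polynomial $\zeta_0$ we have
$\|\eta(w_r)(\zeta-\zeta_0)\|_2\le\|w_r\|\|\zeta-\zeta_0\|_2$. In the limit,
$\sum_i\kappa_i\tens b_i\zeta_0$ is within $\|\zeta-\zeta_0\|_2$ of
$\Dd\tens\Ll$. Let $\zeta_0$ tend to $\zeta$.
\qed

\noindent\textit{Proof of Proposition \ref{pr.unitary}.}
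Let $Z$ be either $1$ or $\eta(e)$ with $e\in S$. Consider
$\eta(w_r)\,Z\,\eta(w_{r'})^*$, the three factors using different copies of $L$.
Split off the last tensor factor of $w_r$ and that of $w_{r'}$. The product
becomes a sum of terms whose central part is $\eta(w)$, with $w$ in $S^{\tens2}$
or $S^{\tens3}$. This part has width at most $D$, and multiplication by the outer
parts can only delete letters inside it. So at most $D$ letters lie between
$\Xi_r$ and the reversed copy of $\Xi_{r'}$.

\noindent
By Lemma~\ref{le.strip}, in $b_iZ\,\eta(w_{r'})^*$ at most $D$ letters precede the
reversed copy of $\Xi_{r'}$. Take adjoints and apply Lemma~\ref{le.strip} again,
now with $r'\to\infty$. We find that
\begin{equation}\label{eq.degree}
b_iZb_l^*\ \text{ has degree at most $D$, for all }i,l.
\end{equation}
The matrix $Q_{il}=b_ib_l^*$ is a projection, because $\sum_i b_i^*b_i=p$. Let $n$
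be the largest degree occurring in its entries, and suppose that $n\ge1$. In
$Q_{ii}=\sum_lQ_{li}^*Q_{li}$ the component of degree $2n$ on the left is zero. On
the right it is $\sum_l(Q_{li}^{(n)})^*\tens Q_{li}^{(n)}$, where $Q^{(n)}_{li}$ is
the component of degree $n$. This tensor represents a sum of positive operators of
rank at most one, so all $Q_{li}^{(n)}$ vanish. This is a contradiction.

\noindent
Thus $Q$ is a scalar projection, of rank $\sum_i\tau(b_ib_i^*)=\tau(p)$. Therefore
$p=1$ and the rank is one. After a change of the basis $(\kappa_i)$ only one $b_i$
is nonzero, and it is a unitary $u$.

\noindent
Take a nonzero $e\in\Y_1$ in a block. The vector $y=u\eta(e)u^*$ lies in
$\Hh_{\Xi_1}$ and has finite degree by (\ref{eq.degree}). Both $E_\K(yy^*)$ and
$E_\K(y^*y)$ are scalar. By Lemma~\ref{le.scalar}, applied to $y$ and $y^*$, it is
orthogonal to all words which begin or end in $\K$. Hence $y\in V'\tens L$.
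\qed

\section{Linearity of Isomorphisms}

Let $\theta:M\to N$ be an isomorphism, with $T$ connected and nondegenerate. We
replace $\theta$ by $\Ad u\circ\theta$, where $u$ comes from
Proposition~\ref{pr.unitary}, and use it to identify $M$ with $N$. The space
$L^2(M)$ now has two gradings, $\F^M_n$ and $\F^N_n$. For a real contraction $A$ of
$\K$ let $\alpha_A=\G(A)$ be its second quantization in the structure of $N$.

\definitie
A closed subspace of $L^2(M)$ is \textit{stable} if it is invariant under the
automorphisms $\alpha_g$ for all orthogonal $g$.

\medskip\noindent
Orthogonal operators are weakly dense in the real contractions, and
$A\mapsto\alpha_A$ is weakly continuous. So a stable subspace is invariant under
all $\alpha_A$.

\begin{lemma}\label{le.first}
A stable subspace $\U\subset\F_1^M$ is contained in $\F_1^N$.
\end{lemma}
\proof
Taking $A$ scalar, we see that $\U$ is graded by the $N$-degree. Suppose that it
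contains a vector $y'$ of $N$-degree $n\ge2$, with a nonzero coefficient at the
colours $f_{c_1},\dots,f_{c_n}$. Let $A=\sum_it_i|f_i\ke\br f_{c_i}|$ with small
real $t_i$. The coefficient $y$ of $t_1\cdots t_n$ in $\alpha_Ay'$ is a nonzero
vector of $\U$. In its words each of $f_1,\dots,f_n$ occurs exactly once.

\noindent
Let orthogonal operators $g_k$ converge weakly to the projection onto $\R f_i$.
The vectors $h_k=\alpha_{g_k}y\in\F_1^M$ converge weakly to $E_{\R f_i}(y)=0$. In
the Fock space of $M$ we have
$\alpha_{g_k}(yy^*)=h_k\tens\bar h_k+\|y\|_2^2\,\Omega$, which converges weakly to
a scalar. Thus $E_{\R f_i}(yy^*)$ is scalar for every $i$. By
Lemma~\ref{le.scalar} all annihilation operators of $N$ kill $y$, so $y=0$. This
is a contradiction.
\qed

\noindent
The next lemma shows that the tensor powers of such a space are determined by the
multiplication alone. It uses the decomposition of an operator into a closable
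and a singular part \cite{Jo}.

\begin{lemma}\label{le.regular}
Let $W$ be a subspace of $V$ such that $\U=W\tens\K\subset\F_1^M$ is stable. Then
$\U^{\tens n}\subset\F_n^M$ is stable, and $\alpha_g$ acts on it as
$(\alpha_g|_\U)^{\tens n}$.
\end{lemma}
\proof
Let $\mu$ be the multiplication map from the $n$-th algebraic tensor power of $\U$
to $L^2(M)$. It intertwines $(\alpha_g|_\U)^{\tens n}$ with $\alpha_g$. Hence the
space
\[
\Sigma=\{\zeta:(0,\zeta)\text{ lies in the closure of the graph of }\mu\}
\]
is stable. Write $\mu=J+C$, where $J$ is the bounded inclusion into $\F_n^M$ and
$C$ takes values in lower $M$-degrees. The map $C$ vanishes on words with
orthonormal real colours. These words span a dense subspace, since their closed
span is invariant under orthogonal maps of the colours, and hence under all
contractions.

\noindent
Given a tensor $z$, take $z_k\to z$ with $Cz_k=0$. Then $z-z_k\to0$ and
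$\mu(z-z_k)\to Cz$. Conversely, $\Sigma$ is contained in the closure of the range
of $C$, because $J$ is bounded. So $\Sigma$ is this closure, and
$J=(1-P_\Sigma)\mu$ with $P_\Sigma$ the projection onto $\Sigma$. Thus $J$ is an
intertwiner too.
\qed

\begin{lemma}\label{le.descend}
Let $W\subset V$ be real and invariant, with $\eta(W)\subset V'\tens L$. Let
$W^\sharp\subset V$ be the orthogonal complement of the common kernel of the
$\Psi_{ab}$ with $e_a,e_b$ in a basis of $W$. Then $W^\sharp\tens\K$ is stable.
\end{lemma}
\proof
Let $\mathcal B$ be the $*$-algebra generated by these $\Psi_{ab}$. By
(\ref{eq.eta}) they are linear combinations of the crossing operators of $T'$.
Therefore $\mathcal B$ commutes with every $\alpha_g$.

\noindent
The space $L^2(M)$ is a direct sum of finite dimensional irreducible
$\mathcal B$-modules. The \textit{strength} of such a module is the norm on it of
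the matrix $(\Psi_{ab})_{e_a,e_b\in W}$. The closed span $L^2_\lambda$ of the
modules of strength $\lambda$ is stable. Write $V=\bigoplus_\lambda V(\lambda)$ in
the same way. All strengths occurring in $V$ are less than $1$, and
$W^\sharp=\bigoplus_{\lambda>0}V(\lambda)$. Since $W$ is invariant, the sum in
(\ref{eq.coproduct}) runs over a basis of $W$. So the constituents of
$V(\lambda_1)\tens\dots\tens V(\lambda_n)$ have strength at most
$\lambda_1\cdots\lambda_n$.

\noindent
We show by downward induction on $\lambda>0$ that $V(\lambda)\tens\K$ is stable.
Assume that $\U=\bigoplus_{\lambda'>\lambda}V(\lambda')\tens\K$ is stable. If
$n\ge2$ and $\lambda_1\cdots\lambda_n\ge\lambda$, then all $\lambda_i>\lambda$.
Hence $L^2_\lambda\cap\F_n^M\subset\U^{\tens n}$ for $n\ge2$, and
\[
V(\lambda)\tens\K=L^2_\lambda\cap\Big(\C\Omega\oplus
\bigoplus_{n\ge2}\U^{\tens n}\Big)^\perp .
\]
This is stable by Lemma~\ref{le.regular}.
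\qed

\noindent\textit{Proof of Theorem \ref{th.main}.}
Put $W_i=\{e\in V_i:\eta(e)\in V'\tens L\}$ and $W=\bigoplus_iW_i$. This space is
real, and it is nonzero by Proposition~\ref{pr.unitary}.

\noindent
We first show that $W$ is invariant. Let $0\ne e\in W_i$ and $z=\Psi_{ab}e\in V_i$.
Since $V=V_+$, the block $V_i$ lies in some $S_j$. By nondegeneracy and
Proposition~\ref{pr.width}, $\eta(e\tens z\tens e)$ has finite width. This vector
is $\eta(z)$ with one letter added at each end, so $\eta(z)$ has finite degree. It
lies in $\Hh_{\Xi_1}$, being the weak limit of $y_{a,k}\eta(e)y_{b,k}$. As at the
end of Section 5, Lemma~\ref{le.scalar} gives $z\in W_i$.

\noindent
By Lemmas~\ref{le.descend} and \ref{le.first}, $W^\sharp\tens\K$ is a stable
subspace of $\F_1^N$. So $\eta(W^\sharp)\subset V'\tens L$, by
Proposition~\ref{pr.eta}. The crossing operators preserve the blocks, so
$W^\sharp$ is the sum of its intersections with them. Thus $W^\sharp\subset W$.
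By (\ref{eq.coproduct}) and the invariance of $W$, the form $t$ now vanishes
whenever one argument is in $W$ and another in $W^\perp$. Connectedness gives
$W=V$, and then $W^\sharp=V_+=V$.

\noindent
We have shown that $\F_1^M$ is stable and contained in $\F_1^N$. Passing to weak
limits in Lemma~\ref{le.regular}, we see that $\alpha_c$ acts as $c^n$ on $\F_n^M$
for scalar $c$. Hence $\F_n^M\subset\F_n^N$ for all $n$, and the two gradings
coincide. The identity map $\F_1^M\to\F_1^N$ is the required $U$. It is real
because it commutes with the adjoint. It intertwines $T_\K$ with $T'_\K$ because
the inner product of $\F_2^M$ is given by $1+T_\K$ and that of $\F_2^N$ by
$1+T'_\K$.

\noindent
Suppose that $T'=T$ and $s(Uh)=vs(h)v^*$ for a unitary $v$. With $h_k=e_1\tens f_k$
we have $s(Uh_k)\,v\,s(h_k)=v\,s(h_k)^2\to v$ weakly. By (\ref{eq.limit}), along a
subsequence the left hand side tends to $\sum_ac_a\Psi_{a1}v$ with
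$\sum_a|c_a|^2\le1$. This operator preserves the degree and has norm less than one
on $\Omega^\perp$. So $v$ is scalar and $U=1$. This determines
$\mathrm{Out}(\G_T)$. Finally, $\G_T\cong p\G_Tp$ forces $p=1$, by
Proposition~\ref{pr.unitary} with $T'=T$.
\qed

\noindent\textbf{Application.}
The operator $T_\K$ does not change, up to equivalence, when labels are repeated.
When there are no repetitions the classification becomes finite dimensional. Call
$T$ \textit{reduced} if the operators $\Psi_{ab}|_V$ generate the algebra
$\bigoplus_iB(V_i)$, for some orthogonal decomposition of $V$ into real subspaces.

\begin{theorem}
Let $T$ and $T'$ be reduced twists, with $T$ connected and nondegenerate. Then
$\G_T\cong\G_{T'}$ if and only if $T'=(O\tens O)T(O\tens O)^*$ for an orthogonal
map $O:V\to V'$.
\end{theorem}
\proof
The condition is clearly sufficient. Conversely, take $U$ from
Theorem~\ref{th.main}. The operators $(\br h|\tens1)T_\K(1\tens|h'\ke)$ span the
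same space as the $\Psi_{ab}\tens1$. So $U$ carries $\bigoplus_iB(V_i)\tens1$ onto
$\bigoplus_iB(V'_i)\tens1$. After renumbering, $U=\bigoplus_iO_i\tens g_i$ with
$O_i:V_i\to V_i'$ and $g_i$ orthogonal. In the intertwining relation the $g_i$
cancel, and $O=\bigoplus_iO_i$ has the required property.
\qed

\noindent
For Speicher's relations with a connected graph, being reduced means that the rows
of $(q_{ij})$ are distinct and nonzero. Among such matrices the factor determines
$(q_{ij})$ up to a permutation of the indices. In Example 3) with $V_1=V_2=\R^n$,
the twist is reduced as soon as the slices of $R$ span the symmetric matrices on
both sides. This holds on a dense open subset of the admissible $R$, which has
dimension $n^2(n+1)^2/4$. There the factors are classified by $R$, up to the
action of $\mathrm O(n)\times\mathrm O(n)$ and the exchange of the two kinds of
particles.

\remark
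Theorem~\ref{th.main} does not cover direct sums, whose factors are free products,
nor degenerate twists. For these we have proved only Theorem~\ref{th.norms}. All
the arguments use infinitely many colours.

\end{document}
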